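\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Au}{\mathcal{A}}
\newcommand{\Lab}{\mathcal{L}}
\newcommand{\Act}{\mathbb{A}}
\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\code}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{On Irrational Faces of Mather's Action Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $C^\infty$ Riemannian metrics on a closed manifold of dimension
$n\geq 3$ and first Betti number $b$. Massart's description of the faces of the
$\alpha$-function on surfaces, and the resulting differentiability of the
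$\beta$-function at completely irrational classes, are shown to hold for all
such metrics if and only if $b\leq 1$ or $(n,b)=(3,2)$. In particular both fail
on every torus of dimension at least three, which disproves a conjecture of
Mather. When $n\geq5$ the same construction gives a $C^\infty$ Lagrangian whose
quotient Aubry set contains an arc.
\end{abstract}

\maketitle

\section{Introduction}

We first fix the notation of Aubry--Mather theory (see \cite{Mr91,Mt03,FFR}).
Let $M$ be a closed connected manifold of dimension $n$ and first Betti number
$b$, and let $L$ be a Tonelli Lagrangian on $TM$. A compactly supported
probability measure $\mu$ on $TM$ is closed if it integrates exact one-forms to
zero; it then has a homology class $[\mu]$. Mather's functions are
\[
\beta(h)=\min_{[\mu]=h}\int L\,d\mu ,\qquad
\alpha(c)=-\min_{\mu}\int (L-\zeta)\,d\mu ,
\]
where $\mu$ ranges over closed measures and $\zeta$ is a closed one-form in the
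class $c\in H^1(M,\R)$. The minima are attained at measures invariant under the
Euler--Lagrange flow, and $\alpha$, $\beta$ are convex and dual to each other.
For a Riemannian metric we take $L=\frac12|\dot x|^2$, so that $\sqrt{2\beta}$
is the stable norm.

Let $h_t(x,y)$ be the least action for $L-\zeta+\alpha(c)$ of a curve going
from $x$ to $y$ in time $t$, and let $h_\infty=\liminf_{t\to\infty}h_t$. The
Aubry set is $\Au_c=\{x: h_\infty(x,x)=0\}$. The quotient Aubry set is the
metric space obtained from $\Au_c$ and the pseudo-distance
$h_\infty(x,y)+h_\infty(y,x)$. We write
\begin{itemize}
\item $F_c$ for the largest face of $\alpha$ with $c$ in its relative interior,
and $\Vect F_c$ for the direction of the affine space it spans in $H^1(M,\R)$;
\item $E_c$ for the space of classes of closed one-forms whose support does not
meet $\Au_c$;
\item $\partial\beta(h)$ for the set of subderivatives of $\beta$ at $h$.
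\end{itemize}
The number of directions in which $\beta$ is differentiable at $h$ is
$b-\dim\partial\beta(h)$. A subspace of homology or cohomology is integer if it
is spanned by integer classes, and $h$ is completely irrational if it lies in
no proper integer subspace.

The main theorem of \cite{Mt03} gives the inclusion $E_c\subset\Vect F_c$ in
every dimension. It also states that on an orientable surface
$E_c=\Vect F_c$ and this space is integer, so that $\beta$ is differentiable at
completely irrational classes. (See \cite{Mr90,Ba94} for twist maps and the
two-torus, and \cite{Mt09b} for gaps in the proof of the surface case. We shall
only use the inclusion.) We determine exactly which manifolds of higher
dimension have these properties.

\begin{theorem}\label{main}
Let $n\geq3$. The following are equivalent.
\begin{enumerate}
\item[(i)] For every $C^\infty$ metric on $M$ and every $c$, $E_c=\Vect F_c$.
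\item[(ii)] For every $C^\infty$ metric on $M$ and every $c$, $\Vect F_c$ is
integer.
\item[(iii)] For every $C^\infty$ metric on $M$, $\beta$ is differentiable at
all completely irrational classes.
\item[(iv)] Either $b\leq1$, or $n=3$ and $b=2$.
\end{enumerate}
\end{theorem}

The difficult implication is (iii)$\Rightarrow$(iv), which we prove in a
quantitative form.

\begin{theorem}\label{examples}
Let $n\geq3$ and $1\leq j<b$. Assume that
\[
j\geq \frac{b}{\lfloor n/2\rfloor}\qquad\mbox{or}\qquad j>\frac{3b}{n+2}.
\]
Then there are a $C^\infty$ metric on $M$, a completely irrational class $h$
and $c\in\partial\beta(h)$ such that $E_c=\{0\}$, $\dim F_c\geq b-j$, and
$\beta$ is differentiable at $h$ in at most $j$ directions.
\end{theorem}

The closest earlier result is due to Burago, Ivanov and Kleiner \cite{BIK}. For
each finite $r$ they found a $C^r$ metric, on a torus whose dimension grows with
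$r$, for which $\beta$ is not differentiable at some completely irrational
class. Mather conjectured that for $C^\infty$ Lagrangians irrationality does
force differentiability; the conjecture is recorded in \cite{Mt09a,Mt13}.
Theorem \ref{examples} disproves it. (The time-periodic formulation asks that
$1$ and the coordinates of $h$ be rationally independent. As $\beta$ is
homogeneous, this is achieved by rescaling $h$.)

In the positive direction, it is proved in \cite{BIK} that on a torus $\beta$ is
differentiable in at least two directions at a completely irrational class.
Massart \cite{Mt09a} showed that if, for a metric on any $M$, $\beta$ is
differentiable at such a class in the radial direction only, then
$2b-1\leq n$. We obtain optimal statements in both situations.

\begin{corollary}\label{sharp}
{\rm (a)} If $n=3$, or if $n\geq4$ is even, then $\T^n$ has a $C^\infty$ metric
for which $\beta$ is differentiable in exactly two directions at some completely
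irrational class. For odd $n\geq5$ the same holds with at most three directions.

{\rm (b)} Let $b\geq2$. Then $M$ has a $C^\infty$ metric for which $\beta$ is
differentiable in the radial direction only at some completely irrational class
if and only if $2b\leq n$.
\end{corollary}

A positive answer for time-periodic Lagrangians on $\T^2$, a setting close to
that of metrics on $\T^3$, is announced in the preprint \cite{Mt09b}. The
argument there yields closed forms on $\T^2$ avoiding the time-zero slice of the
Aubry set, whereas one needs forms on $\T^2\times\T$ avoiding the whole Aubry
set, and the later paper \cite{Mt13} does not list this case as known. In our
example on $\T^3$ the Aubry set has a cross-section contained in a disc, and yet
$E_c=\{0\}$.

Mather also asked in \cite{Mr04} whether the quotient Aubry set of a $C^\infty$
Lagrangian is always totally disconnected, and gave counterexamples of finite
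smoothness. The answer is yes when $n\leq3$ \cite{Mr03,FFR}, and for mechanical
Lagrangians at the zero class \cite{So,FFR}. In the last section we show that in
general it is no.

\begin{theorem}\label{quotient}
If $n\geq5$, there is a $C^\infty$ Tonelli Lagrangian on $M$ whose quotient
Aubry set contains an arc. If moreover $b\geq1$, this happens for a $C^\infty$
Riemannian metric and a suitable cohomology class.
\end{theorem}

We do not settle this last question for $n=4$, and our method says nothing about
analytic Lagrangians.

The obstacle to smooth examples is that a smooth potential vanishing on a thick
Cantor set is flat there, so it cannot make the small gaps expensive to cross.
We let the dynamics do this instead: each gap is regularly magnified to unit
size. The return map we use is affine on finitely many boxes and acts on the
digits of the coordinates, like Moore's generalized shifts \cite{Mo} (see
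\cite{CMPP} for their use in smooth flows). It controls all scales at once
because it simulates itself, an idea borrowed from the theory of cellular
automata and tilings \cite{Ga,DRS}. Metrics which confine the minimizers to
prescribed tubes go back to Hedlund \cite{He}; see also \cite{BB}.

\section{Preliminary results}

In this section $L$ comes from a $C^\infty$ metric. Then $\alpha$ is half the
square of a norm, so it is constant on every segment on which it is affine.
Hence $F_0=\{0\}$, and $c\notin\Vect F_c$ when $c\neq0$. Since
$\alpha(c+\eta)\geq\alpha(c)+\eta(h)$ for $c\in\partial\beta(h)$, we also have
\begin{equation}\label{perp}
c\in\partial\beta(h)\quad\Longrightarrow\quad \Vect F_c\subset h^\perp .
\end{equation}
The space $E_c$ is integer, being the directed union, over the neighbourhoods
$N$ of $\Au_c$, of the annihilators of the images of $H_1(N,\Z)$.

The next proposition follows the method of \cite{BIK,Mt09a}. It uses Ferry's
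lemma (\cite{FFR}, Appendix A): if $E\subset\R^d$ and $\Phi\colon E\to\R^m$
satisfies $|\Phi(x)-\Phi(y)|\leq C|x-y|^2$, then $\Phi(E)$ has zero Hausdorff
measure in dimension $d/2$.

\begin{proposition}\label{upper}
{\rm (a)} If $b\geq2$ and $\Vect F_c=h^\perp$ with $h$ completely irrational,
then $2b\leq n$.

{\rm (b)} If $n=3$ and $\Vect F_c$ is an integer line, then $E_c=\Vect F_c$.
\end{proposition}

\begin{proof}
In both cases $c\neq0$. Let $c\pm\eta\in F_c$. By the existence of $C^{1,1}$
critical subsolutions \cite{Be}, the classes $c\pm\eta$ contain closed Lipschitz
forms $\zeta_\pm$ with $\frac12|\zeta_\pm|^2\leq\alpha(c)$. Their mean $\zeta$
is a critical subsolution for $c$. So on $\Au_c$ it is dual to the velocity of
the geodesics of $\Au_c$, and $\frac12|\zeta|^2=\alpha(c)$ there (\cite{FFR},
Section 2). By strict convexity $\zeta_+=\zeta_-$ on $\Au_c$. Thus every class
in $\Vect F_c$ contains a closed Lipschitz form vanishing on $\Au_c$.

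Let $\hat M$ be the cover of $M$ whose group is the integer lattice of
$H_1(M,\R)$, and let $\hat\Au$ be the lift of $\Au_c$. Integrating such forms for
a basis of $\Vect F_c$, we get a $C^{1,1}$ map $\Phi\colon\hat M\to\R^m$ with
$d\Phi=0$ on $\hat\Au$. It is constant on the geodesics which make up $\hat\Au$,
and each of these meets one of countably many coordinate hypersurfaces. By
Ferry's lemma $\Phi(\hat\Au)$ has zero measure in dimension $(n-1)/2$.

(a) Together with a primitive of $\zeta$, the map $\Phi$ defines an equivariant
map $\hat M\to H_1(M,\R)$. It sends each geodesic of $\hat\Au$ onto a line
parallel to $h$. Such a line is dense modulo the lattice and $\Au_c$ is compact,
so $\hat\Au$ is mapped onto $H_1(M,\R)$. Therefore $\Phi(\hat\Au)=\R^{b-1}$ and
$b-1<(n-1)/2$.

(b) Choose an integer generator of $\Vect F_c$. Then $\Phi$ descends to a map
$M\to\R/\Z$ under which $\Au_c$ has a compact image of measure zero. After
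smoothing the map, this image still misses a closed arc. Pulling back a form of
integral one supported in the arc shows that the generator lies in $E_c$.
\end{proof}

\section{A self-simulating map}

From now on $d=n-1\geq2$.

\subsection{Substitutions with carry}
A \emph{substitution with carry} consists of a finite set $\Lab\subset\Z^\nu$ of
\emph{labels}, integers $A\geq2$ and $\ell\geq3d+5$, a map
$\kappa\colon\Lab\to\{-1,0,1\}$, and a family of words as follows. A
\emph{digit} is an element of $\{0,\dots,A-1\}$. For a label $v$ and a digit $a$
write
\[
a+\kappa(v)=a^++\ep A ,
\]
where $a^+$ is a digit and $\ep\in\{-1,0,1\}$ is the \emph{carry}. For each pair
$(v,\ep)$ arising in this way we are given a word $\theta(v,\ep)$ in the labels,
of length between $\ell$ and $\ell+4$. We require that all these words begin and
end with one and the same label $v_*$, and that for some real matrix $B$ and
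vector $w$,
\begin{equation}\label{subst}
\mbox{sum of the letters of }\theta(v,\ep)\;=\;Bv+\frac{a-a^+}{A}\,w .
\end{equation}

\subsection{The machine}
To these data we associate a partially defined map $f$ on a space of
\emph{configurations} $(q,\xi)$. The \emph{state} $q=(z,r)$ belongs to a finite
set $Q=Z\times R$; we call $z$ the \emph{position} and $r$ the \emph{register}.
The symbol $\xi$ stands for $d$ \emph{stacks}, that is, infinite sequences of
bits, with the top of the stack on the left. Each position carries a label and an
\emph{operation}. An operation removes (\emph{reads}) a fixed number of bits from
the top of each stack, puts back (\emph{writes}) a fixed number of bits, and may
change the register. The map $f$ performs the operation of the current position,
and then applies a partial injection $\pi$ to the state.

Since the operations will refer to $Q$, we name them first, then define $Q$, and
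only then say what they do.

\smallskip
\emph{Names of the operations.} Let $s,s',s''$ be symbols, to be given integer
values later, and let $i$ range over $1,\dots,d$. The operations are
\begin{itemize}
\item the \emph{idle} operation $I$ and the \emph{probes} $J_i$;
\item the \emph{swaps} $S_i(l,l')$, with $l,l'\in\{0,s,s',s'',(d-1)s''\}$;
\item the \emph{gates} $G$, $G'$, $X$, $P_i^{\pm1}$, $T_i^{\pm1}$.
\end{itemize}
The gates $G,G',X$ read and write $s$ bits on every stack. The gate $P_i$ reads
$s$ bits on every stack, and writes $s'$ bits on every stack but the $i$-th. The
gate $T_i$ reads $(d-1)s''$ bits on stack $i$ only, and writes $s''$ bits on
every other stack. For the inverses these numbers are exchanged.

To each operation $o$ we attach a word $\hat o$ of at most $2d+3$ operations, to
be performed from left to right. The word $\hat I$ is empty,
\[
\hat J_i=P_i\,T_i\,J_i\,T_i^{-1}P_i^{-1},\qquad
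\widehat{S_i(l,l')}=P_i\,S_i(l,l')\,P_i^{-1},
\]
and if $o$ is a gate which reads $l_i$ bits and writes $l_i'$ bits on stack $i$,
\[
\hat o=X\,S_1(s,l_1)\cdots S_d(s,l_d)\;o\;S_1(l'_1,s)\cdots S_d(l'_d,s)\,X .
\]

\emph{States.} A \emph{task} is a triple $r=(o,v,\ep)$, where $o$ is an
operation and $\theta(v,\ep)$ is defined. Let $|r|$ be the length of
$\theta(v,\ep)$. The \emph{program} of $r$ is the word
\begin{equation}\label{program}
G\;\hat o\;J_1\cdots J_d\;I\cdots I\;G' ,
\end{equation}
with the number of $I$'s chosen to make its length $|r|$. At most $3d+5$ of its
letters differ from $I$.

The set $R$ consists of the tasks and an extra element $0$. The set $Z$ consists
of $z_0$, $z_1$, and the pairs $(r,k)$ with $r$ a task and $1<k<|r|$. The
positions $z_0,z_1$ carry the operations $G,G'$ respectively, and the label
$v_*$. The position $(r,k)$ carries the $k$-th letter of the program of $r$ and
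the $k$-th letter of $\theta(v,\ep)$. Put $q_0=(z_0,0)$. For $r$ a task and
$r'\in R$ let
\[
\begin{array}{ll}
\pi(z_0,r)=((r,2),r), &
\pi((r,k),r')=((r,k+1),r')\ \mbox{ if } k+1<|r|,\\[2pt]
\pi((r,|r|-1),r)=(z_1,r),\quad & \pi(z_1,0)=q_0 ,
\end{array}
\]
and leave $\pi$ undefined otherwise. This map is injective.

A state is \emph{busy} if its operation is not $I$. Let $Q'$ be the set of busy
states. Then $|Q|\leq C\ell$ and $|Q'|\leq C$, where $C$ depends only on $d$ and
$|\Lab|$.

\smallskip
\emph{Meaning of the operations.} Let $s,s'$ be the least integers with
$2^{ds}\geq A|Q|$ and $2^{(d-1)s'}\geq A|Q'|$. The integer $s''\geq0$ is a free
parameter. With $C$ again depending only on $d$ and $|\Lab|$, we have
\begin{equation}\label{sizes}
2^s\leq C(A\ell)^{1/d},\qquad 2^{s'}\leq CA^{1/(d-1)} .
\end{equation}
Encode the pairs (state, digit) injectively by $d$-tuples $\code{q,a}$ of words
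of $s$ bits. For each $i$, encode the pairs (busy state, digit) injectively by
$d$-tuples $\code{q,a}_i$ whose $i$-th word is empty and whose other words have
$s'$ bits. Let $r(q,a)=(o,v,\ep)$, where $o$ and $v$ are the operation and label
of the position of $q$, and $\ep$, $a^+$ are computed from $v$ and $a$.

The operations $I$ and $J_i$ read and write nothing. The swap $S_i(l,l')$ reads
$l+l'$ bits on stack $i$ and writes them back with the first $l$ and the last
$l'$ exchanged. The gate $T_i$ distributes the bits it reads among the other
stacks, in order. The gate $P_i$ replaces $\code{q,a}$ by $\code{q,a}_i$ for $q$
busy. None of these changes the register. The remaining gates act on pairs
(register; top words) by
\[
\begin{array}{lrcl}
G\colon & (0;\code{q,a}) & \longmapsto & (r(q,a);\code{q,a}),\\[2pt]
G'\colon & (r(q,a);\code{q,a}) & \longmapsto & (0;\code{\pi q,a^+}),\\[2pt]
X\colon & (r;\code{(z,r'),a}) & \longmapsto & (r';\code{(z,r),a}).
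\end{array}
\]
Gates are undefined on arguments of any other form. All operations are
injective. For $G'$, note that $\pi q$ determines $q$, hence $v$, and then $a^+$
determines $a$. This completes the definition of $f$.

\subsection{Simulation}
For a digit $a$ let $\Psi_a(q,\xi)=(q_0,\code{q,a}\xi)$, where each word of
$\code{q,a}$ is put on top of the corresponding stack.

\begin{lemma}\label{simulation}
Let $y=(q,\xi)$ and $r(q,a)=(o,v,\ep)$. The orbit of $\Psi_a(y)$ returns to the
state $q_0$ if and only if $f(y)$ is defined. In that case it performs the
program of $r(q,a)$, its labels spell $\theta(v,\ep)$, and its first return is
$\Psi_{a^+}(f(y))$.
\end{lemma}

\begin{proof}
The first step puts $r=r(q,a)$ in the register, and $\pi$ then runs through the
program of $r$. Write $q=(z,r')$. We claim that $\hat o$ applies $o$ to the stored
register $r'$ and to $\xi$, changes nothing else, and is defined exactly when $o$
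is defined on $(r',\xi)$.

This is clear for $o=I$. If $o$ is a swap on stack $i$ or the probe $J_i$, then
$q$ is busy, so $P_i$ is defined. It uncovers the $i$-th stack of $\xi$, and
$P_i^{-1}$ covers it again. If $o$ is a gate, $X$ puts $r'$ in the register and
stores $r$. The swaps bring to the top the bits of $\xi$ which $o$ has to read.
After $o$, the other swaps put its output back under the stored words, and $X$
exchanges the registers again. This proves the claim.

So the register is $r$ and the stored position is still $z$ when $G'$ is reached.
This gate applies $\pi$ to the stored state if that is possible, replaces $a$ by
$a^+$, and leads to the state $q_0$.
\end{proof}

For an infinite sequence of digits $\mathbf a=(a_1,a_2,\dots)$ let
\[
x(\mathbf a)=(q_0,\code{q_0,a_1}\code{q_0,a_2}\cdots)
=\Psi_{a_1}\bigl(x(a_2,a_3,\dots)\bigr).
\]
The map $f$ is defined at all these configurations. If they can all be iterated
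$N$ times, then by Lemma \ref{simulation} they can all be iterated $\ell N$
times. Hence \emph{the forward orbit of $x(\mathbf a)$ is defined for all time}.

\subsection{Affine model}
Let $\lambda>2$. Choose affine maps $\iota_0,\iota_1$ of $\R$, of slope
$1/\lambda$, which send $[0,1]$ to two subintervals of $(0,1)$ at distance
$\delta>0$ from each other. For a binary word $u=u_1\cdots u_l$ let
$\iota_u=\iota_{u_1}\circ\dots\circ\iota_{u_l}$. This identifies stacks with the
points of a Cantor set, and configurations with points of $Q\times[0,1]^d$. We
place the cubes $\{q\}\times[0,1]^d$ in $\R^d$ by translations, at mutual
distances at least $1$.

The map $f$ is given by finitely many \emph{rules}
$\om\colon(q,u\xi)\mapsto(q^+,u^+\xi)$, where $u$ and $u^+$ are the $d$-tuples of
words read and written. Let $v_\om$ be the label of $q$, and let
\[
D_\om=\{q\}\times\prod_i\iota_{u_i}[0,1],\qquad
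D^+_\om=\{q^+\}\times\prod_i\iota_{u^+_i}[0,1].
\]
We extend $f$ to $D_\om$ as the affine map onto $D_\om^+$ with components
$\iota_{u_i^+}\circ\iota_{u_i}^{-1}$. The boxes $D_\om$ are pairwise disjoint,
because $q$ determines the lengths of the $u_i$. So are the $D^+_\om$, because
$q^+$ determines the operation, and operations are injective. The configurations
in $D_\om$ lie in its interior.

\section{The cost of pseudo-orbits}

A \emph{chain} is a finite sequence of points $x_t\in D_{\om_t}$, which need not
be configurations. Its \emph{cost} is $\sum_t|x_t-f(x_{t-1})|^2$. Set
\[
\bar s=\max(s,s'+s''),\qquad \tau=\frac{(d-1)s''}{(d-1)s''+\bar s},
\]
\[
\Lambda=(\ell+4)\lambda^{2s}+(3d+5)\lambda^{2\bar s},\qquad
\Gamma=\Lambda^{1-\tau}\lambda^{2\tau\bar s}>1 .
\]
This section is devoted to the following estimate.

\begin{proposition}\label{estimate}
Let $\eta$ be a linear form on $\R^\nu$ such that $\|\eta\circ B^k\|=O(\rho^k)$,
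where $\rho\,\Gamma<1$. Then there is a constant $C$ such that every chain
satisfies
\[
\Bigl|\sum_t\eta(v_{\om_t})\Bigr|\leq C(1+\cost).
\]
\end{proposition}

The machine does not depend on $\lambda$, and $\Gamma$ is continuous in
$\lambda$. So in applications it is enough to check $\rho\,\Gamma<1$ for
$\lambda=2$, and then take $\lambda$ slightly larger. For $\lambda=2$,
(\ref{sizes}) gives
\begin{align}
\Gamma&\leq C\bigl(\ell(A\ell)^{2/d}+A^{2/(d-1)}\bigr)
&&\mbox{if } s''=0, \label{gamma1}\\
\Gamma&\leq \ell^{\,3/d+o(1)}
&&\mbox{if } s''=s,\ A=2,\ \ell\to\infty, \label{gamma2}
\end{align}
with $C$ depending only on $d$ and $|\Lab|$. Indeed, in the second case $s'$ is
bounded, so $\Gamma\leq C\ell^{1-\tau}4^{s}$ and $1-\tau\to1/d$.

\subsection{Faults}
A \emph{run} is a finite sequence of rules, called its \emph{steps}, in which the
final state of each rule is the initial state of the next. Nothing is required of
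the bits.

Fix a run and a stack. The \emph{height} $H(t)$ before step $t$ is defined up to
an additive constant: $H(t+1)-H(t)$ is the number of bits written minus the
number of bits read. The \emph{floor} of step $t$ is $H(t)$ minus the number of
bits read. We regard the step as reading the integer \emph{altitudes} $p$ with
floor $<p\leq H(t)$, and as writing those with floor $<p\leq H(t+1)$. Let
$\bar H(t)=\max(H(t),H(t+1))$.

Suppose that step $t_0$ writes altitude $p$. The next step $t_1$ with floor less
than $p$, if there is one, reads this altitude. If the bit read differs from the
bit written, we say there is a \emph{fault} at altitude $p$, with \emph{interval}
$[t_0,t_1]$ and \emph{weight}
\[
W=\sum_{t_0<t\leq t_1}\lambda^{2(H(t)-p)} .
\]
A run without faults on any stack is followed by the orbit of a configuration: it
suffices to give each initial bit the value with which it is read, if it is read.

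\begin{lemma}\label{fault}
If the rules of a chain form a run with a fault as above, then
$\sum_{t_0<t\leq t_1}|x_t-f(x_{t-1})|^2\geq\delta^2/W$.
\end{lemma}

\begin{proof}
A fault on the same stack, at a higher altitude and with interval inside
$[t_0,t_1]$, has a smaller weight. So we may assume there is none. For
$t_0<t\leq t_1$, let $u(t)$ be the word of the bits last written, before step
$t$, at the altitudes $H(t),\dots,p+1$. They were all written at step $t_0$ or
later, so by our assumption they are read with the same values.

Consider only the coordinate of our stack. For $t_0<t<t_1$ step $t$ replaces a
prefix of $u(t)$ so as to form $u(t+1)$, whence
$\iota_{u(t+1)}^{-1}(f(x_t))=\iota_{u(t)}^{-1}(x_t)$. One of the two numbers
$\iota_{u(t_0+1)}^{-1}(f(x_{t_0}))$ and $\iota_{u(t_1)}^{-1}(x_{t_1})$ lies in
$\iota_0[0,1]$, and the other lies in $\iota_1[0,1]$. Therefore
\[
\delta\leq\sum_{t_0<t\leq t_1}\lambda^{H(t)-p}\,|x_t-f(x_{t-1})| ,
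\]
and the Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Derived runs}
A \emph{cycle} is a run going from the state $q_0$ to its next occurrence. By the
definition of $\pi$, a cycle performs one of the programs (\ref{program}), and
any run consists of consecutive cycles and of fewer than $\ell+4$ steps at each
end. In particular any $2\ell+8$ consecutive steps contain every probe $J_i$.

A fault is \emph{short} if $t_1-t_0\leq\ell+4$, and a run is \emph{clean} if it
has no short fault. A cycle of a clean run has no fault. By Lemma
\ref{simulation} it is therefore followed by an orbit going from some $\Psi_a(y)$
to $\Psi_{a^+}(f(y))$. The cycle determines $a$ and the rule applied to $y$: its
first step reads the state of $y$, and the words read by the operation $o$ of $y$
are those read by the letter $o$ in the middle of $\hat o$. What the last step of
a cycle writes is read without fault by the first step of the next cycle. So the
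rules attached to the successive cycles form a run, which we call the
\emph{derived run}, and the digit $a^+$ of one cycle is the digit $a$ of the
next. If $V$ and $V'$ are the sums of the labels of a clean run and of its
derived run, then (\ref{subst}) telescopes and gives
\begin{equation}\label{telescope}
|V-BV'|\leq C .
\end{equation}
Here and in the rest of this section constants may depend on all the data, but
not on the run or the chain.

Fix a stack $i$. Normalize the heights $H'$ of the derived run so that $H=H'+s$
between cycles. Inspection of the words $\hat o$ shows the following, for a cycle
and the corresponding derived step.
\begin{enumerate}
\item[(H1)] Every step of the cycle has $\bar H\leq\bar H'+\bar s$, and the idle
steps have $\bar H\leq\bar H'+s$. Hence the sum of $\lambda^{2\bar H}$ over the
cycle is at most $\Lambda\lambda^{2\bar H'}$.
\item[(H2)] If the derived step is a probe $J_i$ at height $H'$, the cycle
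contains a probe $J_i$ at height $H'-(d-1)s''$.
\item[(H3)] Some step of the cycle has a floor no higher than that of the derived
step.
\end{enumerate}

\begin{lemma}\label{lift}
If the derived run has a fault with interval $[t_0,t_1]$, then the clean run has
a fault on the same stack and at the same altitude, whose interval lies in the
union of the cycles $t_0,\dots,t_1$.
\end{lemma}

\begin{proof}
Let $p$ be the altitude. Among these cycles keep those containing a step with
floor less than $p$. By (H3) the cycles $t_0$ and $t_1$ are kept. Represent a
kept cycle $t$ by an orbit from $\Psi_a(y)$ to $\Psi_{a^+}(f(y))$. If $t>t_0$,
its first step with floor less than $p$ reads the bit of $y$ at altitude $p$. If
$t<t_1$, its last such step writes the bit of $f(y)$ at altitude $p$. For
$t_0<t<t_1$ these two bits are equal, since the derived step has floor at least
$p$. On the other hand the bit left by cycle $t_0$ differs from the bit found by
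cycle $t_1$. So there is a fault between two consecutive kept cycles.
\end{proof}

\subsection{Proof of Proposition \ref{estimate}}
Cut the sequence of rules of the chain wherever the states do not match. Each cut
costs at least $1$, so we get at most $1+\cost$ runs, which we say have level
$0$.

Given the runs of level $K$, scan each of them from left to right. Start a new
piece at step $t_1$ whenever there is a short fault $[t_0,t_1]$ with $t_0$ in the
current piece. The pieces are clean, and their nonempty derived runs are by
definition the runs of level $K+1$. Let $N_K$ be the number of pieces of level
$K$. Each cut comes with a short fault, and each step of level $K$ lies in the
intervals of at most two of these faults. A step of level $K$ corresponds to a
block of consecutive steps at each lower level.

Consider a short fault of level $K$, on stack $i$ and at altitude $p$. Applying
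Lemma \ref{lift} $K$ times, we get a fault of level $0$ within the corresponding
block. We claim that its weight satisfies
\begin{equation}\label{weight}
W\leq C\,\Gamma^K ,
\end{equation}
with $C$ independent of $K$.

Since the original fault is short, $\bar H\leq p+C_0$ on its interval, for some
integer constant $C_0$. By (H1), for $k\leq K$ the corresponding steps of level
$k$ satisfy
\begin{equation}\label{height}
\bar H\leq p+C_0+(K-k)\bar s .
\end{equation}
Take $k=\min(K,\lceil(1-\tau)K\rceil+C_0+1)$. Let us check that the interval of
the fault of level $0$ meets the blocks of at most $2\ell+10$ steps of level $k$.
This is clear if $k=K$. If $k<K$, the definition of $\tau$ gives
\[
k(d-1)s''>C_0+(K-k)\bar s .
\]
If the interval met more blocks, it would contain the whole block of a probe
$J_i$ of level $k$. By (\ref{height}) and $k$ applications of (H2), this block
contains a probe of level $0$ at a height less than $p$. That is impossible in
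the interval of a fault at altitude $p$. Now (\ref{height}) and $k$ applications
of (H1) give
\[
W\leq(2\ell+10)\,\Lambda^k\lambda^{2C_0+2(K-k)\bar s},
\]
which proves (\ref{weight}) because $|k-(1-\tau)K|\leq C_0+2$.

By (\ref{weight}) and Lemma \ref{fault}, the number of cuts of level $K$ is at
most $C\,\Gamma^K\cost$. Summing over the levels, we get
$N_K\leq C\,\Gamma^K(1+\cost)$. Let $V_K$ be the sum of the labels of all steps
of level $K$. It vanishes for large $K$, since derivation shortens runs, and
$|V_K-BV_{K+1}|\leq CN_K$ by (\ref{telescope}). Therefore
\[
|\eta(V_0)|=\Bigl|\sum_{K\geq0}\eta\bigl(B^K(V_K-BV_{K+1})\bigr)\Bigr|
\leq C\sum_{K\geq0}(\rho\,\Gamma)^K(1+\cost),
\]
and the series converges. \qed

\section{Irrational faces}

\subsection{Suspension}\label{suspension}
Take one machine, or finitely many with all their cubes at mutual distances at
least $1$. Let $\Delta\subset\R^d$ be an open cube containing all the cubes, and
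choose a number $t_\om\geq3$ for each rule. We form a manifold $U$ from the
\emph{hub} $\Delta\times(-1,1)$ and the \emph{handles}
$\operatorname{int}D_\om\times(0,t_\om)$. A point $(x,t)$ of a handle is
identified with the point $(x,t)$ of the hub if $t<1$, and with the point
$(f(x),t-t_\om)$ of the hub if $t>t_\om-1$. The vector field $\partial_t$ and the
closed form $dt$ are defined on $U$, and $f$ is the return map to
$\Delta\times\{0\}$.

The manifold $U$ is the interior of an orientable handlebody of dimension $n$. It
can be embedded in $M$ so that the loops through the handles are homotopic to any
prescribed orientation-preserving loops. Indeed, put the hub in a chart, take the
cores of the handles embedded and disjoint, which is possible as $n\geq3$, and
thicken them. Fix such an embedding. Let $\Sigma\subset U$ be the union, over all
$\om$ and all configurations $x\in D_\om$, of the orbit segments of $\partial_t$
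from $(x,0)$ to $(f(x),0)$. This set is compact.

We call a Lagrangian \emph{adapted} if it has the form
\[
L_0(x,\dot x)=\tfrac12|\dot x-Y(x)|^2+V(x),
\]
where the metric, $Y$ and $V$ are $C^\infty$, $V\geq0$ vanishes exactly on
$\Sigma$, and $Y$ is a multiple of $\partial_t$ near $\Sigma$ and equals
$\partial_t$ on $\Sigma$. Such Lagrangians clearly exist. We write $\Act(\gamma)$
for the $L_0$-action of a curve.

\begin{lemma}\label{metric}
Suppose $c\in H^1(M,\R)$ takes the value $t_\om$ on the loop through the handle
$\om$, for every $\om$. Then there are a $C^\infty$ metric and a closed form
$\zeta$ in the class $c$ such that $\frac12|\dot x|^2-\zeta+\frac12$ is adapted.
\end{lemma}

\begin{proof}
A form in the class $c$ differs from $dt$ on $U$ by an exact form. Cutting off a
primitive, we get $\zeta$ in the class $c$ equal to $dt$ near $\Sigma$. Choose a
metric $g_0$ for which $\partial_t$ is dual to $dt$ near $\Sigma$, and a smooth
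$V_0\geq0$ with zero set $\Sigma$. Put $\phi=|\zeta|^2_{g_0}+V_0>0$ and
$g=\phi g_0$. If $Y$ is the $g$-dual of $\zeta$, then
\[
\tfrac12|\dot x|_g^2-\zeta(\dot x)+\tfrac12
=\tfrac12|\dot x-Y|_g^2+\frac{V_0}{2\phi}.
\]
Near $\Sigma$ we have $Y=\partial_t/\phi$, and $\phi=1$ on $\Sigma$.
\end{proof}

\begin{lemma}\label{curves}
Let $L_0$ be adapted. Let $\eta$ be a smooth one-form on $M$ which agrees near
$\Sigma$ with a closed form on $U$, of period $\eta_\om$ along the handle $\om$.
Assume $|\sum_t\eta_{\om_t}|\leq C(1+\cost)$ for all chains. Then there is $C'$
such that every absolutely continuous curve satisfies
\[
\Bigl|\int_\gamma\eta\,\Bigr|\leq C'(1+\Act(\gamma)).
\]
\end{lemma}

\begin{proof}
Cut $\gamma$ into pieces of duration one and a shorter remainder. On each of them
the inequality holds, by the Cauchy--Schwarz inequality. A sequence of curves of
duration one whose actions tend to zero has a subsequence converging uniformly to
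an orbit segment of $\partial_t$ in $\Sigma$. So for small $\ep_0$, the pieces of
action at most $\ep_0$ are as close to such segments as we wish. There are at
most $\Act(\gamma)/\ep_0$ other pieces. Hence it suffices to treat a curve all of
whose pieces have action at most $\ep_0$.

Such a curve stays in a compact neighbourhood of $\Sigma$ in $U$ on which $Y$ is
parallel to $\partial_t$ and $\eta$ is the given closed form. The integral of
$dt$ over any subarc of a piece differs from its duration by at most $1/10$. So
the primitive of $dt$ along $\gamma$ grows by at least $9/10$ on each piece, and
never drops by more than $1/5$. Thus $\gamma$ goes through a sequence of handles
$\om_0,\om_1,\dots$ in the positive direction, passing through the hub in
between. Let $(x_k,t_{\om_k}/2)$ be the point where it first reaches the middle
section during the $k$-th passage. The $x_k$ form a chain.

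The arc between two consecutive such points has bounded duration. The coordinate
$x$ of the hub can be continued along it, and goes from $f(x_{k-1})$ to $x_k$. As
this coordinate is constant along $Y$, its derivative is at most
$C|\dot\gamma-Y|$. So the cost of the chain is at most $C\Act(\gamma)$. Finally
the complement in $U$ of the middle sections is simply connected, whence
$\int_\gamma\eta=\sum_k\eta_{\om_k}+O(1)$.
\end{proof}

\subsection{An irrational substitution}\label{irrational}
Let $\nu=j+m$ with $j,m\geq1$, and let $A$ be prime. Define $B$ on the canonical
basis of $\R^\nu$ by
\[
\begin{array}{ll}
Be_i=\ell e_i+2e_1+e_{i+1}\quad(i<j), & Be_j=\ell e_j+2e_1+A^{-1}e_{j+1},\\[2pt]
Be_i=e_{i+1}\quad(j<i<\nu), & Be_\nu=e_1 .
\end{array}
\]
The labels are the vectors $v\in\{0,1\}^\nu$ with $v_1+\dots+v_j=1$; their number
does not depend on $\ell$ or $A$. Let $\kappa(v)=v_j$ and $w=e_{j+1}$. The
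right-hand side of (\ref{subst}) is then $Bv+(\ep-v_j/A)e_{j+1}$. Its last $m$
coordinates are $0$ or $1$. Its first $j$ coordinates are nonnegative integers,
with sum between $\ell+2$ and $\ell+4$, and the first one is at least $2$. So it
is the sum of the letters of a word of admissible length which begins and ends
with $v_*=e_1$. We take such a word as $\theta(v,\ep)$.

\begin{lemma}\label{spectrum}
The matrix $B$ is primitive and its Perron eigenvector is completely irrational.
With $\rho=(A(\ell/2)^j)^{-1/m}$, there is an $m$-dimensional space of linear
forms $\eta$ such that $\|\eta\circ B^k\|=O(\rho^k)$. These forms vanish on the
Perron eigenvector.
\end{lemma}

\begin{proof}
The graph of $B$ contains the circuit $1\to2\to\dots\to\nu\to1$ and a loop, so
$B$ is primitive. This circuit is the only simple one through the edge
$j\to j+1$. Hence the characteristic polynomial of $B$ is
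\[
\chi(x)=x^mP(x)-1/A ,
\]
where $P\in\Z[x]$ is the characteristic polynomial of the upper left $j\times j$
block. The polynomial $Ax^\nu\chi(1/x)=Ax^jP(1/x)-x^\nu$ satisfies Eisenstein's
criterion at $A$, so $\chi$ is irreducible over $\mathbb Q$. The rational linear
forms vanishing on the Perron eigenvector make up a proper $B$-invariant
subspace, which must then be zero.

The upper left block is $\ell$ times the identity plus a nonnegative matrix with
column sums at most $3$, so the roots of $P$ are within $3$ of $\ell$. On the
circle $|x|=\rho<1$ we get $|x^mP(x)|\geq\rho^m(\ell-4)^j>1/A$, since $\ell>8$.
By Rouch\'e's theorem $\chi$ has $m$ roots of modulus less than $\rho$, and we
take the corresponding invariant space of linear forms. The last assertion holds
because the Perron eigenvalue is at least $\ell$.
\end{proof}

Let $V$ be the sum of the labels over an initial segment of the orbit of
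$x(\mathbf a)$. By Lemma \ref{simulation} and (\ref{telescope}), for each fixed
$k$ we have $V=B^kV'+O(1)$ with $V'\in\R_+^\nu$. By the Perron--Frobenius
theorem, the intersection of the closed cones $B^k\R^\nu_+$ is the Perron ray.
So the direction of $V$ tends to that ray as the segment grows.

\subsection{Proof of Theorem \ref{examples}}
Identify $H_1(M,\R)$ with $\R^b$ in such a way that $\Z^b$ is twice the integer
lattice. Then every element of $\Z^b$ is represented by an orientation-preserving
loop. We first choose machines, with labels in $\Z^b$.

\emph{Suppose $j>3b/(n+2)$.} We use one machine, built on the substitution of
\ref{irrational} with $\nu=b$, $m=b-j$, $A=2$ and $s''=s$. The hypothesis reads
$j/m>3/d$. Since $\rho\leq C\ell^{-j/m}$, (\ref{gamma2}) gives $\rho\,\Gamma<1$
for large $\ell$. Let $\mathcal W$ be the space of linear forms given by Lemma
\ref{spectrum}.

\emph{Suppose $j\geq b/\lfloor n/2\rfloor$.} Let $\nu=\min(b,\lfloor n/2\rfloor)$,
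which is at least $2$ because $j<b$. Consider the substitution of
\ref{irrational} for the decomposition $\nu=1+m$, and take $s''=0$. We have
$2m\leq d-1$, so $\rho\leq C(A\ell)^{-2/(d-1)}$. By (\ref{gamma1}),
\[
\rho\,\Gamma\leq C\bigl(\ell\,(A\ell)^{\frac2d-\frac2{d-1}}
+\ell^{-\frac2{d-1}}\bigr).
\]
This is less than $1$ if we choose first $\ell$ and then the prime $A$ large.
Choose $j$ coordinate subspaces of dimension $\nu$ which together span $\R^b$,
and use one copy of this machine in each of them. Let $\mathcal W$ be the
annihilator of the $j$ Perron eigenvectors. Since $m=\nu-1$, the restriction of
an element of $\mathcal W$ to each of the subspaces lies in the space given by
Lemma \ref{spectrum}.

In both cases $\mathcal W\subset H^1(M,\R)$ has dimension at least $b-j$ and
annihilates the Perron eigenvectors. A chain splits into at most $1+\cost$ chains
each of which stays in one machine. So the conclusion of Proposition
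\ref{estimate} holds for all $\eta\in\mathcal W$ and all chains.

Let $c$ be three times the sum of the coordinates, and let
$t_\om=c(v_\om)\geq3$. Embed $U$ so that the loop through the handle $\om$ has
class $v_\om$. Take the metric of Lemma \ref{metric}, so that
$L_0=L-\zeta+\frac12$ is adapted. Let $\eta\in\mathcal W$, and let $\mu$ be a
compactly supported probability measure invariant under the geodesic flow. Apply
Lemma \ref{curves} to geodesics of duration $T$, integrate with respect to $\mu$,
divide by $T$ and let $T\to\infty$. We obtain
$|\eta([\mu])|\leq C'\int L_0\,d\mu$. Hence $\int(L_0-\sigma\eta)\,d\mu\geq0$
whenever $|\sigma|\leq1/C'$, which means that
\begin{equation}\label{alpha}
\alpha(c+\sigma\eta)\leq\tfrac12 .
\end{equation}

For each machine, the forward orbit of $(x(\mathbf a),0)$ under $\partial_t$
stays in $\Sigma$. A limit of time averages along it is a closed measure $\mu_i$
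with $\int L_0\,d\mu_i=0$. Its class satisfies $c([\mu_i])=1$, and lies on the
Perron ray of the machine by the end of \ref{irrational}. By Lemma
\ref{spectrum}, no nonzero rational linear form vanishes on all the $[\mu_i]$. As
there are only countably many such forms, some convex combination $\mu$ of the
$\mu_i$ has a completely irrational class $h$. Since $\eta(h)=0$, (\ref{alpha})
gives
\[
\beta(h)\leq\int L\,d\mu=c(h)-\tfrac12
\leq(c+\sigma\eta)(h)-\alpha(c+\sigma\eta),
\]
so $c+\sigma\eta\in\partial\beta(h)$. By convexity $\partial\beta(h)$ contains a
neighbourhood of $c$ in $c+\mathcal W$. Thus $\mathcal W\subset\Vect F_c$, and
$\beta$ is differentiable at $h$ in at most $j$ directions. Finally $E_c$ is
integer and, by (\ref{perp}), contained in $h^\perp$. So it is zero. \qed

\medskip
\emph{Proof of Theorem \ref{main}.}
We have (i)$\Rightarrow$(ii) because $E_c$ is integer.

Assume (ii). Let $h$ be completely irrational, and let $c$ be in the relative
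interior of $\partial\beta(h)$, so that $\partial\beta(h)\subset F_c$. By
(\ref{perp}) the integer space $\Vect F_c$ is zero, which proves (iii).

If (iv) fails, Theorem \ref{examples} applies with $j=b-1$. Indeed its first
condition holds when $n\geq4$ and $b\geq2$, and its second one holds when $n=3$
and $b\geq3$. So (iii) fails.

Assume (iv). If $\Vect F_c=\{0\}$, which is always the case for $b\leq1$, then
$E_c=\Vect F_c$. Otherwise $(n,b)=(3,2)$ and $\Vect F_c$ is a line. This line is
integer by Proposition \ref{upper}(a), so it equals $E_c$ by Proposition
\ref{upper}(b). \qed

\medskip
\emph{Proof of Corollary \ref{sharp}.}
For (a), apply Theorem \ref{examples} with $b=n$, taking $j=2$ if $n=3$ or $n$ is
even, and $j=3$ otherwise. There are always at least two directions by
\cite{BIK}. For (b), if $2b\leq n$ apply Theorem \ref{examples} with $j=1$.
Conversely, if $\dim\partial\beta(h)=b-1$ and $c$ is in the relative interior of
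$\partial\beta(h)$, then $\Vect F_c=h^\perp$ by (\ref{perp}), and Proposition
\ref{upper}(a) applies. \qed

\section{On quotient Aubry sets}

We now prove Theorem \ref{quotient}, so $d\geq4$. Consider the substitution with
\[
\Lab=\{-1,0,1\}\subset\Z,\qquad\kappa(v)=v,\qquad
\theta(v,\ep)=0\,\ep\,0\cdots0 ,
\]
all words having length $\ell=3d+5$. Then (\ref{subst}) holds with $B=1/A$ and
$w=1$. Take $s''=0$. Since $2/(d-1)<1$, (\ref{gamma1}) gives $\Gamma<A$ for large
$A$. So Proposition \ref{estimate} applies to the identity of $\R$, with
$\rho=1/A$.

Take all $t_\om=3$, any embedding of $U$ in $M$, and any adapted Lagrangian
$L_0$. If $b\geq1$, we may give all the handles the same nonzero real homology
class, and take for $L_0$ the Lagrangian of Lemma \ref{metric}. So it is enough
to find an arc in the quotient Aubry set of $L_0$ at the zero class. The critical
value of $L_0$ is zero, since $L_0\geq0$ and $L_0$ vanishes along the forward
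orbit of $x(\mathbf a)$. Here and below we identify $x$ with $(x,0)\in U$.

Let $\psi\colon U\to\R/\Z$ be a smooth map which vanishes on the hub and has
degree $v_\om$ along the handle $\om$. Let $\eta$ be a smooth one-form on $M$
equal to $d\psi$ near $\Sigma$. A curve of small action starting in $\Sigma$ stays
near $\Sigma$, because $V>0$ outside $\Sigma$. So if its ends are configurations,
the integral of $\eta$ along it is an integer. Lemma \ref{curves}, applied to the
iterates of a closed curve $\gamma$, gives $|\int_\gamma\eta|\leq C'\Act(\gamma)$.
Hence there is $\ep_1>0$ such that, for closed curves based at a configuration in
$\Sigma$,
\begin{equation}\label{loops}
\Act(\gamma)<\ep_1\quad\Longrightarrow\quad\int_\gamma\eta=0 .
\end{equation}

Next we construct curves of small action. View $K$ digits $a_1\cdots a_K$ as the
base $A$ expansion of an element $N$ of $\Z/A^K\Z$, with $a_K$ the units digit,
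and put $\Psi_N=\Psi_{a_1}\circ\dots\circ\Psi_{a_K}$. For each label $v$ choose a
configuration $y_v$ with label $v$ at which $f$ is defined; any configuration in
position $((I,v,v),2)$ will do. Apply Lemma \ref{simulation} $K$ times. At each
level at most one step has a nonzero label; this label is added to the digit, and
the carry is handed to the level below. So the orbit of $\Psi_N(y_v)$ reaches
$\Psi_{N+v}(f(y_v))$ in $\ell^K$ steps, and the sum of its labels is the carry out
of $a_1$.

For every $y$, the point $\Psi_N(y)$ is within $C\lambda^{-sK}$ of $x(\mathbf a)$
if $\mathbf a$ begins with the digits of $N$. Let $\mathbf a$, $\mathbf a'$ begin
with the digits of $N$, $N+v$ respectively. Deforming the above orbit during its
first and last unit of time, we get a curve $\gamma$ from $x(\mathbf a)$ to
$x(\mathbf a')$, of duration $3\ell^K$, such that
\begin{equation}\label{cheap}
\Act(\gamma)\leq\delta_K,\qquad\int_\gamma\eta=\mbox{carry out of }a_1 ,
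\end{equation}
where $\delta_K$ depends only on $K$ and tends to $0$ as $K\to\infty$.

Taking $v=0$ shows that every $x(\mathbf a)$ lies in the Aubry set. If
$\mathbf a\neq\mathbf a'$ and $\sum a_kA^{-k}=\sum a'_kA^{-k}$, then for large
$K$ their first $K$ digits represent consecutive integers. Taking $v=\pm1$ shows
that $x(\mathbf a)$ and $x(\mathbf a')$ have the same image in the quotient Aubry
set. Since $x(\cdot)$ and $h_\infty$ are continuous, the map
$\sum a_kA^{-k}\mapsto x(\mathbf a)$ induces a continuous path from $[0,1]$ to the
quotient Aubry set.

Suppose this path is constant. Fix $K$ with $3\delta_K<\ep_1$. For
$N\in\Z/A^K\Z$ let $x_N=x(\mathbf a)$, where $\mathbf a$ consists of the digits
of $N$ followed by zeros. Let $\gamma_N$ be the curve from $x_N$ to $x_{N+1}$
given by (\ref{cheap}). There is a carry out of $a_1$ only for $N=A^K-1$, so
\[
\sum_N\int_{\gamma_N}\eta=1 .
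\]
By assumption there are curves $\sigma_N$ from $x_0$ to $x_N$, and $\sigma'_N$
from $x_N$ to $x_0$, with actions less than $\ep_1/3$. Applying (\ref{loops}) to
the closed curves $\sigma_{N+1}\sigma'_{N+1}$ and
$\sigma_N\gamma_N\sigma'_{N+1}$, we find
\[
\int_{\gamma_N}\eta=\int_{\sigma_{N+1}}\eta-\int_{\sigma_N}\eta .
\]
The sum over $N\in\Z/A^K\Z$ is zero, a contradiction. So the path is not
constant, and its image contains an arc. This proves Theorem \ref{quotient}.
\qed

\end{document}
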